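\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\T{\mathbb{T}}
\newcommand\M{\mathcal{M}}
\newcommand\s{\mathcal{S}}
\newcommand\Lf{\mathcal{L}}
\newcommand\one{\mathbf{1}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\av}[1]{\langle #1 \rangle}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\les}{\lesssim}

\begin{document}
\title[The sharp logarithmic exponent for the disc multiplier]{The sharp logarithmic exponent for the disc multiplier and planar Bochner--Riesz means}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $4/3<p<4$ we prove that the Bochner--Riesz operator of order $\lambda$ has norm $\lambda^{-|1/p-1/2|+o(1)}$ on $L^p(\R^2)$ as $\lambda\to0$. The best previous exponent, due to Carbery and Seeger, was four times as large. We also find the sharp power of the logarithm for the $L^p$ norms of circular partial sums of double Fourier series, and for the multiplier of the regular polygon. Besicovitch sets therefore account for all of the failure of the disc multiplier in this range, up to an iterated logarithm. The proof rests on a restricted type estimate on $L^4$, which comes from a bilinear inequality that does not depend on the number of scales.
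\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
The planar Bochner--Riesz operator $S^\lambda$ is the Fourier multiplier transformation with symbol $(1-|\xi|^2)_+^\lambda$, and $S^0$ is the disc multiplier. Carleson and Sj\"olin \cite{CaSj} proved that for $4/3\le p\le4$ the operator $S^\lambda$ is bounded on $L^p(\R^2)$ whenever $\lambda>0$. Fefferman \cite{FeBall} proved that $S^0$ is bounded only for $p=2$. For the other $p$ in this range the norm of $S^\lambda$ must blow up as $\lambda\to0$. The rate of blow-up determines how much regularity is needed to sum Fourier series and integrals over discs.

For $p<4/3$ and $p>4$, radial functions are the natural test for radial multipliers, and there are precise endpoint results for them; see Garrig\'os and Seeger \cite{GaSe} and Kim \cite{Kim}, and see \cite{HNS} for general functions in high dimensions. For $4/3<p<4$ radial functions do not detect the blow-up at all, because $S^0$ is bounded on them \cite{He}. The known obstruction comes from Besicovitch sets. Put
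\[
a=a(p)=\Bigl|\frac1p-\frac12\Bigr|.
\]
Fefferman's argument, applied to the sets of Keich \cite{Ke}, gives $\norm{S^\lambda}_{p\to p}\ge c\lambda^{-a}$. C\'ordoba's estimate \cite{Co79} for a single thin annulus, summed over the annuli, gives $\norm{S^\lambda}_{p\to p}\le C\lambda^{-5a}$.

Carbery and Seeger \cite{CaSe} recently lowered the exponent $5a$ to $4a$. They also showed that the disc multiplier mollified at scale $\delta$ has norm comparable to $\log(1/\delta)$ on $L^4$. Thus $4a$ is the correct exponent at $p=4/3$ and $p=4$, and nothing better can come from interpolating operator norms on $L^2$ and $L^4$. The gap between $a$ and $4a$ remained for $4/3<p<4$. We show that the correct exponent there is $a$.

\begin{thm}\label{thm:BR}
Let $4/3<p<4$ and $0<\lambda\le1/2$. Then
\[
C_p^{-1}\lambda^{-a}\le\norm{S^\lambda}_{L^p(\R^2)\to L^p(\R^2)}\le C_p\,\lambda^{-a}\Bigl(\log\frac1\lambda\Bigr)^{3a}.
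\]
\end{thm}

We obtain the corresponding result for the circular partial sums
\[
\sigma_Rf(x)=\sum_{n\in\Z^2,\ |n|\le R}\widehat f(n)e^{in\cdot x}
\]
of a double Fourier series.

\begin{thm}\label{thm:torus}
Let $4/3<p<4$ and $R\ge4$. Then
\[
C_p^{-1}(\log R)^{a}\le\norm{\sigma_R}_{L^p(\T^2)\to L^p(\T^2)}\le C_p(\log R)^{a}(\log\log R)^{3a}.
\]
\end{thm}

The question goes back to C\'ordoba's paper \cite{Co77} on the regular polygon with $N$ sides. He showed that the multiplier norm is bounded by a power of $\log N$ for $4/3\le p\le4$. Accomazzo, Di Plinio, Hagelstein, Parissis and Roncal \cite{ADHPR} lowered this power, but it remained above $a$. We write $\norm m_{M_p}$ for the norm on $L^p(\R^2)$ of the operator $m(D)$ with symbol $m$.

\begin{thm}\label{thm:polygon}
Let $4/3<p<4$, and let $P$ be a regular polygon with $N$ sides centered at the origin. Then
\[
C_p^{-1}(\log N)^{a}\le\norm{\one_P}_{M_p}\le C_p(\log N)^{a}(\log\log N)^{3a}.
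\]
\end{thm}

The new content of these theorems is the upper bounds. They determine the exponent, but we have not been able to remove the iterated logarithm, and the method is limited to two dimensions.

All three upper bounds follow from one estimate at $p=4$, Theorem \ref{thm:main} below. It says that the large $L^4$ norm found in \cite{CaSe} cannot occur for functions of essentially constant modulus on their support. For radial functions a restricted weak type estimate at the endpoint was proved by Chanillo \cite{Ch}, and this is a model for our result.

To prove it we square the function and use the orthogonality of Fefferman \cite{FeNote} and C\'ordoba \cite{Co79}. As in \cite{Se,TVV,CaSe}, we sort pairs of frequencies by the distance between them. With $K=\log_2(1/\delta)$, this costs one factor of $K$, which Besicovitch sets make necessary. The earlier arguments also separate the $K$ dyadic annuli and lose a further power of $K$ in summing them. We keep the annuli together and prove a bilinear estimate for the whole singular multiplier, Proposition \ref{prop:bil}. Its only loss is a logarithm of the quantity to be estimated, so it can be used in a bootstrap. Its proof uses a stopping time of the kind familiar from sparse domination \cite{Le}.

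Section \ref{sec:mult} contains the $L^4$ estimate and its consequences, including the proofs of the theorems above. In Section \ref{sec:red} we reduce the $L^4$ estimate to the bilinear one. Section \ref{sec:local} collects some local estimates, and Section \ref{sec:proof} proves the bilinear estimate. The Appendix recalls the proof of the lower bounds.

We use the convention $\widehat f(\xi)=\int f(x)e^{-ix\cdot\xi}dx$. The notation $A\les B$ means $A\le CB$, where $C$ may depend on $p$ and on fixed auxiliary constants, but never on $\delta$, $\lambda$, $R$ or $N$.

\section{Multiplier theorems}\label{sec:mult}
Let $\rho(\xi)=1-|\xi|^2$. For $0<\delta\le1/4$ we consider multipliers of two kinds.
\begin{enumerate}
\item[(R)] $m=\mu\circ\rho$, where $\mu\in C^2(\R)$ vanishes on $(-\infty,\delta]$ and
\[
|\mu^{(k)}(t)|\le t^{-k},\qquad 0<t\le1,\quad k=0,1,2.
\]
\item[(P)] $m=\one_P$, where $\delta=N^{-2}$ and $P$ is a regular polygon with $N$ sides inscribed in the circle $\{\rho=\delta\}$.
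\end{enumerate}
Both kinds are supported in $\{\rho\ge\delta\}$. In case (P) we have $\rho\le\delta+\sin^2(\pi/N)<11\delta$ on $\partial P$, so $m=1$ on $\{\rho\ge11\delta\}$.

\begin{thm}\label{thm:main}
Let $m$ be of type {\rm(R)} or {\rm(P)}, and let $K=\log_2(1/\delta)$. Then for all $f\in L^2\cap L^\infty$,
\[
\norm{m(D)f}_4^4\le CK(\log K)^3\,\norm f_\infty^2\norm f_2^2.
\]
\end{thm}

In particular $m(D)$ maps the Lorentz space $L^{4,1}$ to $L^4$ with norm $O((K\log^3K)^{1/4})$. It has norm at most $1$ on $L^2$. For $2<p<4$ we apply real interpolation with parameter $\theta=4a$, and for $p<2$ we use duality. This gives
\begin{equation}\label{eq:Lp}
\norm m_{M_p}\les(K\log^3K)^{a},\qquad 4/3<p<4.
\end{equation}

\begin{remark}
Type (R) includes constant multiples of the smoothly mollified disc multiplier. For that multiplier the $L^4\to L^4$ norm is comparable to $K$ by \cite{CaSe}. So $L^{4,1}$ cannot be replaced by $L^4$, and \eqref{eq:Lp} fails at $p=4$. The power of $K$ in Theorem \ref{thm:main} is sharp, by interpolation and Proposition \ref{prop:lower}(i) below.
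\end{remark}

Next we remove the truncation at $\delta$.

\begin{cor}\label{cor:mult}
Let $4/3<p<4$, and let $w$ be positive and nondecreasing on $(0,1]$. Suppose that $\mu$ vanishes on $(-\infty,0]$, is $C^2$ on $(0,\infty)$, and satisfies $|\mu^{(k)}(t)|\le w(t)t^{-k}$ for $0<t\le1$ and $k=0,1,2$. Then
\[
\norm{\mu\circ\rho}_{M_p}\les\sum_{n\ge0}w(2^{1-2^n})\,\bigl(2^n(n+1)^3\bigr)^{a}.
\]
\end{cor}
\begin{proof}
Let $\delta_n=2^{-2^n}$. Let $\phi$ be smooth, with $\phi=0$ on $(-\infty,1]$ and $\phi=1$ on $[2,\infty)$. Set $\mu_0=\mu\,\phi(\cdot/\delta_1)$, and for $n\ge1$ set $\mu_n=\mu\,[\phi(\cdot/\delta_{n+1})-\phi(\cdot/\delta_n)]$. Then $\mu=\sum\mu_n$. Each $\mu_n\circ\rho$ is $Cw(2\delta_n)$ times a multiplier of type (R) with $\delta=\delta_{n+1}$. Apply \eqref{eq:Lp} to each term.
\end{proof}

To state the lower bounds, define the logarithmic Bochner--Riesz multiplier $\ell_\beta$ to be $(\log(e/\rho))^{-\beta}$ in the open unit disc and $0$ elsewhere. The following proposition comes from the argument of \cite{FeBall,Ke}; see also \cite{CaSe,dlS}. A proof is given in the Appendix.

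\begin{prop}\label{prop:lower}
Let $1<p<\infty$.
\begin{enumerate}[\rm(i)]
\item Let $0<\delta\le1/2$. If $|m|\le1$, $m=1$ on $\{\rho\ge\delta\}$ and $m=0$ on $\{\rho\le-\delta\}$, then $\norm m_{M_p}\gtrsim(\log(1/\delta))^a$.
\item $\norm{S^\lambda}_{p\to p}\gtrsim\lambda^{-a}$ for $0<\lambda\le1/2$.
\item $\ell_\beta\notin M_p$ for $0\le\beta<a$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm:BR}, \ref{thm:torus} and \ref{thm:polygon}]
We may assume that $p\ne2$, so $a>0$. We may also assume that $R$ and $N$ are large.

For Theorem \ref{thm:BR}, apply Corollary \ref{cor:mult} with $w(t)=t^\lambda$. The terms of the series grow geometrically until $2^n\approx1/\lambda$, and then decay faster than geometrically. So the sum is $O((\lambda^{-1}\log^3(1/\lambda))^a)$. The lower bound is Proposition \ref{prop:lower}(ii).

Theorem \ref{thm:polygon} follows from \eqref{eq:Lp}, Proposition \ref{prop:lower}(i) and dilation invariance.

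For Theorem \ref{thm:torus}, let $k=\lfloor R^2\rfloor$. Let $\phi$ be smooth, with $\phi=0$ on $(-\infty,1/2]$ and $\phi=1$ on $[1,\infty)$. The continuous function $m(\xi)=\phi(k+1-|\xi|^2)$ agrees on $\Z^2$ with the symbol of $\sigma_R$. De Leeuw's restriction theorem \cite{dL} gives $\norm{\sigma_R}_{p\to p}\le\norm m_{M_p}$. The dilate $m(\sqrt{k+1}\,\xi)=\phi((k+1)\rho(\xi))$ is a constant multiple of a multiplier of type (R) with $\delta=1/(2k+2)$. So \eqref{eq:Lp} gives the upper bound.

Conversely, Jodeit's extension theorem \cite{Jo} states that the piecewise bilinear extension
\[
\widetilde m(\xi)=\sum_{|n|\le R}(1-|\xi_1-n_1|)_+(1-|\xi_2-n_2|)_+
\]
satisfies $\norm{\widetilde m}_{M_p}\les\norm{\sigma_R}_{p\to p}$. Proposition \ref{prop:lower}(i) applies to $\widetilde m(R\,\cdot)$ with $\delta=4/R$.
\end{proof}

Thus $a(p)$ is the critical logarithmic regularity, both for the multiplier and for the function. Part (i) of the next corollary was known for $\beta>4a$ by \cite{CaSe}.

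\begin{cor}\label{cor:crit}
Let $4/3<p<4$ and $\beta>0$.
\begin{enumerate}[\rm(i)]
\item $\ell_\beta\in M_p$ if $\beta>a$, and $\ell_\beta\notin M_p$ if $\beta<a$.
\item Let $\Lambda_\beta$ be the space of $f\in L^p(\T^2)$ with
\[
\norm{f(\cdot+h)-f}_p=O\bigl((\log(1/|h|))^{-\beta}\bigr)\quad\text{as }h\to0.
\]
If $\beta>a$, then $\sigma_Rf\to f$ in $L^p$ for every $f\in\Lambda_\beta$. If $\beta<a$, this fails for some $f\in\Lambda_\beta$.
\end{enumerate}
\end{cor}
\begin{proof}
Part (i) follows from Corollary \ref{cor:mult} with $w(t)=C(\log(e/t))^{-\beta}$, and from Proposition \ref{prop:lower}(iii).

For (ii), fix $\psi\in C_c^\infty(\R^2)$ supported in $\{|\xi|\le2\}$ and equal to $1$ on the unit disc. Put $V_R=\psi(D/R)$. For $f\in\Lambda_\beta$ we have $\norm{f-V_{R/2}f}_p=O((\log R)^{-\beta})$. Since $\sigma_Rf-f=(\sigma_R-I)(f-V_{R/2}f)$, Theorem \ref{thm:torus} gives convergence for $\beta>a$.

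In the other direction, $\sigma_R=\sigma_RV_R$. By Bernstein's inequality, $V_R$ maps $L^p$ to the Banach space $\Lambda_\beta$ with norm $O((\log R)^\beta)$. Hence $\norm{\sigma_R}_{\Lambda_\beta\to L^p}\gtrsim(\log R)^{a-\beta}$, and the uniform boundedness principle finishes the proof.
\end{proof}

We do not know what happens in the borderline case $\beta=a$.

\section{Reductions toward Theorem \ref{thm:main}}\label{sec:red}
\subsection{The bilinear estimate}
Fix a constant $C_0\ge1$. Let $\gamma_1,\gamma_2:\R\to\R$ be Lipschitz functions such that
\begin{equation}\label{eq:trans}
|\gamma_1'(s)|,\ |\gamma_2'(t)|\le C_0,\qquad \gamma_2'(t)-\gamma_1'(s)\ge C_0^{-1}
\end{equation}
for almost all $s$ and $t$. Put $d_j(\xi)=|\xi_2-\gamma_j(\xi_1)|$. Let $m_1,m_2$ be multipliers such that $m_j$ is supported in $\{d_j\le C_0\}$, is $C^2$ on $\{d_j>0\}$, and satisfies
\begin{equation}\label{eq:mikh}
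|\partial^\alpha m_j|\le C_0\,d_j^{-|\alpha|},\qquad|\alpha|\le2.
\end{equation}
No curvature is assumed, and $m_j$ may jump across the graph of $\gamma_j$.

\begin{prop}\label{prop:bil}
Let $f_1,f_2\in L^2$ satisfy $\norm{f_j}_\infty\le C_0$. Put $u=m_1(D)f_1$, $v=m_2(D)f_2$, and
\[
E=\norm{f_1}_2^2+\norm{f_2}_2^2,\qquad Y=\norm u_4^4+\norm v_4^4.
\]
If $E>0$, then
\[
\norm{uv}_2^2\le C\,E\log^3\Bigl(e+\frac YE\Bigr),
\]
where $C$ depends only on $C_0$.
\end{prop}

This is proved in Section \ref{sec:proof}. The inequality keeps its form under an affine change of the frequency variable. Indeed, a translation multiplies each function by a character, and a linear map multiplies $\norm{uv}_2^2$, $E$ and $Y$ by the same Jacobian.

In the rest of this section we deduce Theorem \ref{thm:main}.

\subsection{Localization}
We fix a small constant $\epsilon$ with $1/\epsilon\in\Z$, and then a large integer $l_0$. Both are absolute. For $\delta$ bounded below the operators $m(D)$ are uniformly bounded on $L^4$, and $\norm f_4^4\le\norm f_\infty^2\norm f_2^2$. So we may assume that $\delta$ is small.

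Cover the unit circle by finitely many open discs $B$ centered on it, each so small that $|\rho|\le4^{-l_0}$ on $B$. Choose a smooth partition of unity $\psi_0+\sum_B\psi_B=1$ on the closed unit disc, with $\psi_B\in C_c^\infty(B)$ and with $\psi_0$ supported in the open unit disc. A compactly supported $C^2$ function on $\R^2$ has an integrable inverse Fourier transform. Hence $(m\psi_0)(D)$ is uniformly bounded on $L^4$. The operators $\psi_B(D)$ are bounded on $L^2$ and $L^\infty$.

We may therefore assume that $\widehat f$ is supported in one disc $B$, that $f\ne0$, and that $\norm f_\infty\le1$. Put
\[
F=m(D)f,\qquad X=\norm F_4^4/\norm f_2^2.
\]
Since $F\in L^2$ has compact spectrum, $X$ is finite. We must prove that $X\les K\log^3K$.

\subsection{Decomposition}
The spectrum of $F$ lies in the convex set $B\cap\{\rho\ge\delta\}$. So the spectrum of $F^2$ is covered by the sets
\[
Z_l=\{2z:\ 4^{-l-1}<\rho(z)\le4^{-l}\},\qquad l\ge l_0,\quad 4^{-l}\ge\delta.
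\]
There are at most $K$ of them, and
\begin{equation}\label{eq:levels}
\norm F_4^4=(2\pi)^{-2}\sum_l\int_{Z_l}|\widehat{F^2}|^2.
\end{equation}
We use the identity
\begin{equation}\label{eq:mid}
\rho\Bigl(\frac{\xi+\xi'}2\Bigr)=\frac{\rho(\xi)}2+\frac{\rho(\xi')}2+\frac{|\xi-\xi'|^2}4.
\end{equation}
For $\xi,\xi'$ in the closed unit disc all three terms on the right are nonnegative. If also $\xi+\xi'\in Z_l$, it follows that
\begin{equation}\label{eq:close}
\rho(\xi),\ \rho(\xi')\le2\cdot4^{-l},\qquad|\xi-\xi'|\le2\cdot2^{-l}.
\end{equation}

Fix $l$. For a unit vector $\omega$ define the affine map
\[
A_{l,\omega}\eta=(1-4^{-l}\eta_2)\,\omega+2^{-l}\eta_1\,\omega^\perp .
\]
It satisfies
\begin{equation}\label{eq:resc}
4^l\rho(A_{l,\omega}\eta)=2\eta_2-\eta_1^2-4^{-l}\eta_2^2.
\end{equation}
Let $\theta(\xi)$ be the polar angle of $\xi$, measured from the center of $B$. Choose $\vartheta\in C_c^\infty(-1,1)$ with $\sum_{k\in\Z}\vartheta(\cdot-k)=1$. For integer pairs $\sigma=(i,k)$ with $|i|\le2^l/\epsilon$ and $0\le k\le2/\epsilon$, put
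\[
\chi_\sigma(\xi)=\vartheta\bigl(2^l\theta(\xi)/\epsilon-i\bigr)\,\vartheta\bigl(4^l\rho(\xi)/\epsilon-k\bigr).
\]
These functions have bounded overlap, and they sum to $1$ on the set $B\cap\{0\le\rho\le2\cdot4^{-l}\}$. If $\omega$ is the direction of a point of $\supp\chi_\sigma$, then $\chi_\sigma\circ A_{l,\omega}$ lies in a fixed bounded subset of $C_c^\infty$. So the kernels of $\chi_\sigma(D)$ are uniformly bounded in $L^1$.

Let $f_\sigma=\chi_\sigma(D)f$ and $F_\sigma=\chi_\sigma(D)F=m(D)f_\sigma$. Then
\begin{equation}\label{eq:pieces}
\norm{f_\sigma}_\infty\les1,\qquad\sum_\sigma\norm{f_\sigma}_2^2\les\norm f_2^2,\qquad\sum_\sigma\norm{F_\sigma}_4^4\les\norm F_4^4.
\end{equation}
The last inequality follows by interpolating the bounds $L^2\to\ell^2(L^2)$ and $L^\infty\to\ell^\infty(L^\infty)$.

Let $\mathcal P_l$ be the set of pairs $(\sigma,\tau)$ for which there are points $\xi\in\supp\chi_\sigma$ and $\xi'\in\supp\chi_\tau$, both in the closed unit disc, with $\xi+\xi'\in Z_l$. By \eqref{eq:close},
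\[
\widehat{F^2}=\sum_{(\sigma,\tau)\in\mathcal P_l}\widehat{F_\sigma F_\tau}\quad\text{on }Z_l,
\]
and each index occurs in $O(1)$ pairs. The spectrum of $F_\sigma F_\tau$ lies in a sector of aperture $O(2^{-l})$ around $\supp\chi_\sigma$. These sectors have bounded overlap, so
\begin{equation}\label{eq:orth}
\int_{Z_l}|\widehat{F^2}|^2\les\sum_{(\sigma,\tau)\in\mathcal P_l}\norm{F_\sigma F_\tau}_2^2.
\end{equation}

\begin{lem}\label{lem:pair}
Let $(\sigma,\tau)\in\mathcal P_l$. Put $E_{\sigma\tau}=\norm{f_\sigma}_2^2+\norm{f_\tau}_2^2$ and $Y_{\sigma\tau}=\norm{F_\sigma}_4^4+\norm{F_\tau}_4^4$. If $E_{\sigma\tau}>0$, then
\[
\norm{F_\sigma F_\tau}_2^2\les E_{\sigma\tau}\log^3(e+Y_{\sigma\tau}/E_{\sigma\tau}).
\]
\end{lem}
\begin{proof}
There are three cases.

\emph{Case 1: $m$ is of type {\rm(P)} and $\epsilon4^{-l}\le11\delta$.} Now $2^{-l}\les1/N$. So on $\supp\chi_\sigma$ the function $\one_P$ agrees with a product of $O(1)$ indicators of half-planes. These are bounded multipliers on $L^4$, and hence $\norm{F_\sigma}_4^4\les\norm{f_\sigma}_4^4\les\norm{f_\sigma}_2^2$. The same holds for $\tau$, and Cauchy--Schwarz gives $\norm{F_\sigma F_\tau}_2^2\les E_{\sigma\tau}$.

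\emph{Case 2: Case 1 does not hold, and one index, say $\sigma=(i,k)$, has $k\ge2$.} Then $\rho\ge\epsilon4^{-l}$ on $\supp\chi_\sigma$. For type (P) this means that $m=1$ there. For either type, $(m\chi_\sigma)\circ A_{l,\omega}$ has bounded support and bounded $C^2$ norm. Thus $\norm{F_\sigma}_\infty\les1$, and $\norm{F_\sigma F_\tau}_2^2\les\norm{f_\tau}_2^2$.

\emph{Case 3: Case 1 does not hold, and both indices have $k\le1$.} Take $\xi,\xi'$ as in the definition of $\mathcal P_l$. Since $\rho(\xi),\rho(\xi')\le2\epsilon4^{-l}$, \eqref{eq:mid} and \eqref{eq:close} give
\[
(1-8\epsilon)^{1/2}\,2^{-l}\le|\xi-\xi'|\le2\cdot2^{-l}.
\]
Let $\omega=\xi/|\xi|$ and $A=A_{l,\omega}$. Choose the sign of $\omega^\perp$ so that the first coordinate $t$ of $A^{-1}\xi'$ is positive. Then $0.8\le t\le2.1$. Put $I_1=[-0.1,0.1]$ and $I_2=[t-0.1,t+0.1]$. For small $\epsilon$ we can choose bump functions $\psi_1,\psi_2$ with uniformly bounded derivatives, such that $\psi_j$ is supported in $I_j\times[-1,4]$, and such that $\psi_1=1$ on $\supp(\chi_\sigma\circ A)$ and $\psi_2=1$ on $\supp(\chi_\tau\circ A)$.

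Let $\Gamma$ be the unit circle for type (R), and $\partial P$ for type (P). In $[-3,3]\times[-1,6]$ the curve $A^{-1}\Gamma$ is the graph of a Lipschitz function $\gamma$ with
\[
|\gamma'(s)-s|\le0.1 .
\]
For the circle this follows from \eqref{eq:resc}, as $l\ge l_0$. For the polygon, the normal at a point of $\partial P$ makes an angle at most $\pi/N$ with the radius. This changes the rescaled slope by $O(2^l/N)$, which is $O(\epsilon^{1/2})$ because Case 1 does not hold.

Extend $\gamma|_{I_j}$ to a function $\gamma_j$ on $\R$, linearly on each side and without enlarging the range of slopes. Then $|\gamma_1'|\le0.2$ and $0.6\le\gamma_2'\le2.3$, so \eqref{eq:trans} holds.

Put $m_j=\psi_j\cdot(m\circ A)$. On $\supp\psi_j$ we have $d_j\les1$. For type (P), $m_j$ equals $\psi_j$ above the graph and $0$ below it, so \eqref{eq:mikh} is clear. For type (R), $m_j$ vanishes below the graph. Above the graph and on $\supp\psi_j$, the polynomial \eqref{eq:resc} is comparable to $d_j$ and has bounded derivatives. So \eqref{eq:mikh} follows from the chain rule.

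In the coordinates $\eta$, the functions $F_\sigma$ and $F_\tau$ are obtained by applying $m_1(D)$ and $m_2(D)$ to $f_\sigma$ and $f_\tau$. Proposition \ref{prop:bil} and \eqref{eq:pieces} give the lemma.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} given Proposition \ref{prop:bil}}
Let $W=e+X$. For every $y\ge0$ we have $\log^3(e+y)\les(1+y/W)\log^3W$, as one sees by considering $y\le W$ and $y>W$ separately. By \eqref{eq:orth}, Lemma \ref{lem:pair} and \eqref{eq:pieces},
\[
\int_{Z_l}|\widehat{F^2}|^2\les\log^3W\sum_{(\sigma,\tau)\in\mathcal P_l}\Bigl(E_{\sigma\tau}+\frac{Y_{\sigma\tau}}W\Bigr)\les\norm f_2^2\,\log^3W .
\]
Summing over $l$ in \eqref{eq:levels}, we obtain
\[
X\les K\log^3(e+X).
\]
Since $X$ is finite and $\log^3(e+X)\les1+X^{1/2}$, it follows that $X\les K^2$. Inserting this bound on the right gives $X\les K\log^3K$. \qed

\section{Local estimates}\label{sec:local}
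From now on we are in the setting of Proposition \ref{prop:bil}, and constants may depend on $C_0$. A \emph{square} is a dyadic square of side length at least $1$. We write $r(Q)$, $c_Q$ and $\widehat Q$ for the side length, the center and the dyadic parent of $Q$. For $g\ge0$ put
\[
w_Q(x)=\Bigl(1+\frac{|x-c_Q|}{r(Q)}\Bigr)^{-4},\qquad\av g_Q=\frac1{|Q|}\int_{\R^2}g\,w_Q.
\]
With $\M$ the Hardy--Littlewood maximal operator, we have
\begin{equation}\label{eq:av}
\av g_Q\les\inf_Q\M g,\qquad\av g_Q\les\av g_{\widehat Q}.
\end{equation}

\begin{lem}\label{lem:weak}
Let $Q$ be a square and $t>0$. The union of the squares $R\subset Q$ with $\av g_R>t$ has measure at most $Ct^{-1}|Q|\av g_Q$.
\end{lem}
\begin{proof}
For $R\subset Q$ we have $|R|^{-1}w_R\les|Q|^{-1}w_Q$ outside $3Q$. Hence
\[
\av g_R\le C'\inf_R\M(g\one_{3Q})+C'\av g_Q.
\]
If $t\ge2C'\av g_Q$, the lemma follows from the weak type $(1,1)$ of $\M$. For smaller $t$ it is trivial.
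\end{proof}

We now split $u$ and $v$ at each scale $r\ge1$. The functions $d_j$ are Lipschitz. By mollifying an indicator function we obtain smooth functions $\Phi_j^r$ such that $\Phi_j^r=1$ on $\{d_j\le C_0/r\}$, $\Phi_j^r=0$ on $\{d_j\ge2C_0/r\}$, and $|\partial^\alpha\Phi_j^r|\les r^{|\alpha|}$. Put
\[
u^r=\Phi_1^r(D)u,\qquad u_r=u-u^r,\qquad v^r=\Phi_2^r(D)v,\qquad v_r=v-v^r.
\]
Note that $u^1=u$ and $v^1=v$. For a square $Q$ of side $r$, define
\[
\Theta_Q=|u_r|^2+|v_r|^2.
\]
The next lemma is the only place where the boundedness of $f_1$ and $f_2$ is used.

\begin{lem}\label{lem:short}
For every square $Q$ we have $\av{\Theta_Q}_Q\les1$.
\end{lem}
\begin{proof}
Let $r=r(Q)$. By \eqref{eq:mikh}, the multiplier $n=m_1(1-\Phi_1^r)$ is $C^2$ and satisfies $|\partial^\alpha n|\les r^{|\alpha|}$ for $|\alpha|\le2$. By Leibniz's rule and Plancherel's theorem, $n(D)$ and its adjoint are bounded on $L^2(w_Q^{-1})$, uniformly in $Q$. By duality $n(D)$ is bounded on $L^2(w_Q)$. Thus $\av{|u_r|^2}_Q\les\av{|f_1|^2}_Q\les1$. The same argument applies to $v_r$.
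\end{proof}

The parts $u^r$ and $v^r$ are handled by the classical estimate for transversal curves.

\begin{lem}\label{lem:local}
Let $Q$ be a square of side $r$. Suppose that $U_1,U_2\in L^2$ and that $\widehat{U_j}$ is supported in $\{d_j\le2C_0/r\}$. Then
\[
\int_Q|U_1U_2|^2\les|Q|\,\av{|U_1|^2}_Q\av{|U_2|^2}_Q.
\]
\end{lem}
\begin{proof}
Choose a Schwartz function $\varphi_Q$ with spectrum in $\{|\xi|\le1/r\}$, such that $|\varphi_Q|\ge1$ on $Q$ and $|\varphi_Q|^2\les w_Q$. Then $V_j=\varphi_QU_j$ has spectrum in $N_j=\{d_j\le C/r\}$.

Fix $\zeta\in\R^2$. If $\xi\in N_1\cap(\zeta-N_2)$, then
\[
|\xi_2-\gamma_1(\xi_1)|\les1/r,\qquad|\zeta_2-\gamma_1(\xi_1)-\gamma_2(\zeta_1-\xi_1)|\les1/r.
\]
By \eqref{eq:trans}, the second condition confines $\xi_1$ to an interval of length $O(1/r)$. So $|N_1\cap(\zeta-N_2)|\les r^{-2}$. Cauchy--Schwarz gives
\[
|\widehat{V_1}*\widehat{V_2}|^2\les r^{-2}\,|\widehat{V_1}|^2*|\widehat{V_2}|^2.
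\]
Integrating, we get $\norm{V_1V_2}_2^2\les|Q|^{-1}\norm{V_1}_2^2\norm{V_2}_2^2$, which implies the lemma.
\end{proof}

\section{Proof of the main proposition}\label{sec:proof}
We now prove Proposition \ref{prop:bil}. We may assume that $Y<\infty$. Put
\[
\Theta=|u|^2+|v|^2,\qquad W=e+Y/E,\qquad\lambda(Q)=1+\av\Theta_Q.
\]
Then $\norm\Theta_1\les E$ and $\norm\Theta_2^2\les WE$. For a square $Q$ of side $r$ define
\[
p_Q=u^rv^r.
\]
If $Q$ is a unit square, then $p_Q=uv$. Since $u^r=u-u_r$ and $v^r=v-v_r$, Lemma \ref{lem:short} gives
\begin{equation}\label{eq:long}
\av{|u^r|^2+|v^r|^2}_Q\les\lambda(Q).
\end{equation}

\subsection{The initial squares}
Let $\s_0$ be the family of maximal squares with $\av\Theta_Q>1$. Maximal squares exist because $\Theta\in L^1$. Let $\Omega_0$ be their union. By \eqref{eq:av} and the weak type of $\M$,
\begin{equation}\label{eq:Om0}
|\Omega_0|\les E.
\end{equation}

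The complement of $\Omega_0$ is a union of unit squares $Q$ with $\av\Theta_Q\le1$. The weights $w_Q$ of all unit squares have bounded sum. So Lemma \ref{lem:local} gives
\begin{equation}\label{eq:outside}
\int_{\R^2\setminus\Omega_0}|uv|^2\les\sum_Q\av\Theta_Q^2\le\sum_Q\av\Theta_Q\les E.
\end{equation}

For $Q\in\s_0$, maximality and \eqref{eq:av} give $\lambda(Q)\les1$. By Lemma \ref{lem:local}, \eqref{eq:long} and \eqref{eq:Om0},
\begin{equation}\label{eq:top}
\sum_{Q\in\s_0}\int_Q|p_Q|^2\les E.
\end{equation}

\subsection{The stopping time}
Let $Q$ be a square with $r(Q)>1$. Its \emph{successors} are the maximal squares $R\subsetneq Q$ such that
\begin{equation}\label{eq:stop}
\av{\Theta+\Theta_Q}_R>C_1\lambda(Q).
\end{equation}
By Lemma \ref{lem:short}, $\av{\Theta+\Theta_Q}_Q\les\lambda(Q)$. So Lemma \ref{lem:weak} lets us fix $C_1$ so large that the successors of $Q$ have total measure at most $|Q|/2$.

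Let $\Lf(Q)$ be the partition of $Q$ into its successors and the remaining unit squares. Then
\begin{equation}\label{eq:leaf}
\av{\Theta+\Theta_Q}_R\les\lambda(Q)\qquad\text{for all }R\in\Lf(Q).
\end{equation}
Indeed, the remaining unit squares do not satisfy \eqref{eq:stop}. If $R$ is a successor, then $\widehat R$ either equals $Q$ or does not satisfy \eqref{eq:stop}, and we use \eqref{eq:av}. Define
\[
h_Q=\sum_{R\in\Lf(Q)}\one_R\,(p_R-p_Q).
\]
A unit square has no successors, and for it we put $h_Q=0$.

Let $\s_{k+1}$ be the family of all successors of squares in $\s_k$, and let $\Omega_k$ be the union of $\s_k$. Then
\begin{equation}\label{eq:Omk}
|\Omega_k|\le2^{-k}|\Omega_0|.
\end{equation}
At each point of $\Omega_0$ the construction stops after finitely many steps at a unit square $R$, where $p_R=uv$. By telescoping,
\begin{equation}\label{eq:tele}
uv\,\one_{\Omega_0}=\sum_{Q\in\s_0}\one_Q\,p_Q+\sum_{k\ge0}H_k,\qquad H_k=\sum_{Q\in\s_k}h_Q.
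\end{equation}

\subsection{The estimate for one square}
We claim that
\begin{equation}\label{eq:hQ}
\norm{h_Q}_2^2\les|Q|\,\lambda(Q)\log(e\lambda(Q)).
\end{equation}
The point is that $\lambda(Q)$ appears essentially to the first power, and that the number of scales between $Q$ and the squares of $\Lf(Q)$ does not appear.

Let $r=r(Q)>1$, let $R\in\Lf(Q)$, and let $s=r(R)$. Write
\begin{equation}\label{eq:diff}
p_R-p_Q=(u^s-u^r)\,v^s+u^r\,(v^s-v^r).
\end{equation}
Since $s\le r$, each of the four factors has its spectrum in the appropriate set $\{d_j\le2C_0/s\}$. So Lemma \ref{lem:local} applies to both products on $R$.

By \eqref{eq:long} for $R$ and by \eqref{eq:leaf},
\[
\av{|v^s|^2}_R\les\lambda(R)\les\lambda(Q),\qquad\av{|u^r|^2}_R\les\av{\Theta+\Theta_Q}_R\les\lambda(Q).
\]
For the differences we use $u^s-u^r=u_r-u_s$ and $v^s-v^r=v_r-v_s$. Lemma \ref{lem:short} for $R$ gives
\[
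\av{|u^s-u^r|^2+|v^s-v^r|^2}_R\les\av{\Theta_Q}_R+\av{\Theta_R}_R\les1+\av{\Theta_Q}_R.
\]
Applying Lemma \ref{lem:local} to \eqref{eq:diff} and summing over $R$, we obtain
\begin{equation}\label{eq:hQ2}
\norm{h_Q}_2^2\les\lambda(Q)\sum_{R\in\Lf(Q)}|R|\,\bigl(1+\av{\Theta_Q}_R\bigr).
\end{equation}

Consider the step function $b=\sum_{R\in\Lf(Q)}\av{\Theta_Q}_R\one_R$, which is supported in $Q$. By \eqref{eq:leaf}, $b\le C\lambda(Q)$. By Lemmas \ref{lem:weak} and \ref{lem:short}, $|\{b>t\}|\les|Q|/t$. Therefore
\[
\int b\les|Q|+|Q|\int_1^{C\lambda(Q)}\frac{dt}t\les|Q|\log(e\lambda(Q)).
\]
Together with \eqref{eq:hQ2}, this proves \eqref{eq:hQ}.

\subsection{Summation}
Let $G=1+\M\Theta$. By \eqref{eq:av} we have $\lambda(Q)\les G$ on $Q$. The squares in $\s_k$ are disjoint, and at least half of each lies outside $\Omega_{k+1}$. So \eqref{eq:hQ} gives
\begin{equation}\label{eq:Hk}
\norm{H_k}_2^2\les\int_{\Omega_k\setminus\Omega_{k+1}}G\log(eG).
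\end{equation}

By \eqref{eq:Om0} and the weak $(1,1)$ and strong $(2,2)$ bounds for $\M$,
\begin{equation}\label{eq:G}
|\{x\in\Omega_0:G(x)>t\}|\les E/t\quad(t\ge1),\qquad\int_{\Omega_0}G^2\les WE.
\end{equation}
We use the first bound on the set where $G\le W^2$. Where $G>W^2$ we have $G\log(eG)\les G^{3/2}\le G^2/W$, and we use the second bound. This yields
\begin{equation}\label{eq:GlogG}
\int_{\Omega_0}G\log(eG)\les E+E\int_1^{W^2}\log(et)\,\frac{dt}t\les E\log^2W.
\end{equation}

Let $k_0=\lceil4\log_2W\rceil$. The sets $\Omega_k\setminus\Omega_{k+1}$ are disjoint. By Cauchy--Schwarz, \eqref{eq:Hk} and \eqref{eq:GlogG},
\begin{equation}\label{eq:early}
\Bigl\lVert\sum_{k<k_0}H_k\Bigr\rVert_2^2\le k_0\sum_{k<k_0}\norm{H_k}_2^2\les E\log^3W.
\end{equation}
For the remaining terms, H\"older's inequality, \eqref{eq:Om0}, \eqref{eq:Omk} and \eqref{eq:G} give
\[
\norm{H_k}_2^2\les\int_{\Omega_k}G^{3/2}\les|\Omega_k|^{1/4}(WE)^{3/4}\les2^{-k/4}WE.
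\]
Hence
\begin{equation}\label{eq:late}
\sum_{k\ge k_0}\norm{H_k}_2\les(2^{-k_0/4}WE)^{1/2}\le E^{1/2}.
\end{equation}
Combining \eqref{eq:outside}, \eqref{eq:top}, \eqref{eq:tele}, \eqref{eq:early} and \eqref{eq:late}, we get $\norm{uv}_2^2\les E\log^3W$. This proves Proposition \ref{prop:bil}, and with it Theorem \ref{thm:main}. \qed

\section*{Appendix: A note on the lower bounds}
We prove Proposition \ref{prop:lower}. The argument is Fefferman's \cite{FeBall}, with the rectangles of Keich \cite{Ke}. By duality we may assume that $p\ge2$.

\subsection*{The rectangles}
For each $l\ge1$ there are $2^l$ rectangles $T$ of dimensions $2^l\times4^l$, with long sides parallel to unit vectors $\omega_T$, such that
\[
\Bigl|\bigcup T\Bigr|\les l^{-1}\sum|T|,\qquad\sum\one_{T+3\cdot4^l\omega_T}\les1.
\]
After a dilation by $4^{-l}$, one may take as their axes the unit segments that start at $x_2=0$ and run upward along the lines
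\[
x_1=\sum_{k=1}^le_k2^{-k}(x_2-k/l),\qquad e_k\in\{0,1\}.
\]
To see this, let $(j-1)/l\le x_2\le j/l$. The terms with $k\ge j$ vary by $O(2^{-j}/l)$, and there are $2^{j-1}$ choices for the other terms. So the horizontal section of the union has measure $O(1/l+2^{j-l})$, which gives the first bound. For $x_2\ge3/2$ the lines are $2^{-l-1}$-separated, which gives the second.

\subsection*{The test}
Let $\Pi$ be the indicator of $\{2\eta_2>\eta_1^2\}$. In the half-plane $x_2>0$, its inverse Fourier transform is a nonzero multiple of $x_2^{-3/2}e^{-ix_1^2/(2x_2)}$. So we can fix $\varphi\in C_c^\infty((-\frac12,\frac12)^2)$ with $0\le\varphi\le1$ and with small support, such that $J(\Pi)\ne0$, where
\[
J(n)=\int n(\eta)\,e^{3i\eta_2}\,|\widehat\varphi(\eta)|^2\,d\eta.
\]
For a rectangle $T$ with center $c$ and direction $\omega$, put
\[
g_T(x)=e^{i\omega\cdot(x-c)}\varphi\bigl(2^{-l}(x-c)\cdot\omega^\perp,\,-4^{-l}(x-c)\cdot\omega\bigr),\qquad f_T=g_T(\cdot-3\cdot4^l\omega).
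\]
By Plancherel's theorem,
\[
\Bigl|\int m(D)f_T\;\overline{g_T}\Bigr|=(2\pi)^{-2}|T|\,|J(m\circ A_{l,\omega})|.
\]
Sum over $T$, and let $V=\sum|T|$. By the Marcinkiewicz--Zygmund inequality and H\"older's inequality, the sum is at most
\[
\norm m_{M_p}\Bigl\lVert\Bigl(\sum|f_T|^2\Bigr)^{1/2}\Bigr\rVert_p\Bigl\lVert\Bigl(\sum|g_T|^2\Bigr)^{1/2}\Bigr\rVert_{p'}\les\norm m_{M_p}\,V^{1/p}\,V^{1/2}(V/l)^{a}.
\]
Since $1/p+1/2+a=1$, we obtain, for every bounded multiplier $m$,
\begin{equation*}
\norm m_{M_p}\gtrsim l^{a}\inf_\omega|J(m\circ A_{l,\omega})|.\tag{A}
\end{equation*}

\subsection*{Proof of Proposition \ref{prop:lower}}
Since $\norm m_{M_p}\ge\norm m_\infty$, in (i) and (ii) it is enough to consider small $\delta$ and $\lambda$. We use \eqref{eq:resc} in each case.

In (i), take $l=\lceil\frac14\log_2(1/\delta)\rceil$. Then $4^l\delta\to0$ as $\delta\to0$. So $m\circ A_{l,\omega}\to\Pi$ boundedly and almost everywhere, uniformly in $m$ and $\omega$.

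In (ii), take $l=\lceil1/\lambda\rceil$. Then $4^{l\lambda}\le16$, and $4^{l\lambda}\rho_+^\lambda\circ A_{l,\omega}\to\Pi$ almost everywhere as $\lambda\to0$.

In (iii), $(l\log4)^\beta\,\ell_\beta\circ A_{l,\omega}\to\Pi$ almost everywhere as $l\to\infty$.

In the last two cases the functions do not depend on $\omega$ and are dominated by $C(1+|\eta|)$. By dominated convergence and (A), the three multiplier norms are at least constant multiples of $(\log(1/\delta))^a$, $\lambda^{-a}$ and $l^{a-\beta}$ respectively. Letting $l\to\infty$ in the last case completes the proof. \qed

\end{document}
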